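\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}

\begin{document}

\keywords{Profinite groups, Probabilistic identities, Splitting automorphisms, Lie methods}
\subjclass[2020]{20E18, 20P05, 20F40, 20D45}

\title[Many elements of prime order]{Profinite groups with many elements\\ of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $p$ be a prime and $G$ a finite or profinite group in which the solutions of $x^p=1$ have measure at least $\varepsilon>0$. We prove that $G$ has a pronilpotent normal subgroup of $(p,\varepsilon)$-bounded index, and that $G^e$ is nilpotent of $p$-bounded class for some $(p,\varepsilon)$-bounded $e$. This settles the Larsen--Shalev conjecture on probabilistic identities for the words $x^p$. We also prove the L\'evai--Pyber conjecture for the equation $x^p=1$ in finitely generated profinite groups.
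\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. A group in which many elements have order $p$ is expected to be close to nilpotent. The model case is that where such elements fill a coset $gH$ of a normal subgroup $H$. Then $g$ induces on $H$ a splitting automorphism, that is, an automorphism $\varphi$ such that $\varphi^p=1$ and $h^{\varphi^{p-1}}\cdots h^\varphi h=1$ for all $h\in H$. The first part of the next theorem is due to Kegel \cite{keg}, who built on work of Hughes and Thompson. The second is due to Khukhro \cite{kh86}.

\begin{theorem}\label{kk} A finite group $H$ with a splitting automorphism of order dividing a prime $p$ is nilpotent. Its class is bounded in terms of $p$ and the number of generators of $H$.
\end{theorem}

Much less is known when the solutions are only assumed to be numerous. For a word $w$ in $k$ variables and a profinite group $G$, let $P_w(G)$ be the Haar measure of the set of solutions of $w=1$ in $G^k$. We call $w\neq1$ a probabilistic identity of $G$ if $P_w(G)>0$. For a residually finite group these notions refer to its profinite completion. Larsen and Shalev \cite{ls16} asked whether a finitely generated residually finite group with a probabilistic identity must satisfy a law. The affirmative answer is now known as the Larsen--Shalev conjecture (see \cite{pv}). L\'evai and Pyber \cite{lp} conjectured that if $P_{x^n}(G)>0$, then some coset of an open subgroup of the profinite group $G$ consists of solutions of $x^n=1$. This is Problem 14.53 in the Kourovka Notebook.

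For the word $x^2$ both questions are answered in \cite{mann,lp}, and for $x^3$ in \cite{sae,am}. Larsen and Shalev \cite{ls18} showed that a profinite group with $P_{x^n}(G)>0$, where $n$ is odd, is virtually prosoluble. As far as we know, neither question has been answered for $x^p$ with any prime $p\geq5$, even for finitely generated pro-$p$ groups. Our main result treats all primes. It needs no assumption on generation and is uniform in finite groups.

\begin{theorem}\label{main} Let $p$ be a prime and $G$ a finite or profinite group such that $P_{x^p}(G)\geq\varepsilon>0$. Then $G$ has an open pronilpotent normal subgroup of $(p,\varepsilon)$-bounded index. Moreover, there is a number $e=e(p,\varepsilon)$ such that $G^e$ is nilpotent of class at most $c$, where $c$ depends only on $p$.
\end{theorem}

\begin{corollary}\label{cor} Let $G$ be a profinite or residually finite group with the probabilistic identity $x^p$. Then $G$ satisfies a law $[x_1^e,\dots,x_{c+1}^e]\equiv1$. If $G$ is finitely generated, it is virtually nilpotent.
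\end{corollary}

The prime $p$ cannot be replaced by $p^2$. Let $\zeta$ be a primitive $p$th root of unity and let $\varphi$ act on the additive group $A=\mathbb Z_p[\zeta]$ as multiplication by $\zeta$. The pro-$p$ group $\mathbb F_p[[A]]\rtimes(A\rtimes\langle\varphi\rangle)$ is finitely generated and is not virtually nilpotent. Yet all its elements outside a subgroup of index $p$ have order dividing $p^2$.

Theorem \ref{main} leads to the following result on cosets.

\begin{theorem}\label{coset} Let $G$ be a profinite group with $P_{x^p}(G)>0$. Then there are an open subgroup $H$, an element $g$ and an integer $a\geq1$ such that $x^{p^a}=1$ for all $x\in gH$. If $G$ is finitely generated, one can take $a=1$.
\end{theorem}

Thus the L\'evai--Pyber conjecture holds for prime $n$ and finitely generated $G$. We do not decide whether $a=1$ is possible in general. As noted in \cite{am}, that would bound the index of a nontrivial Hughes subgroup, which is an open problem for $p\geq5$.

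The central step of the proof works for many other words.

\begin{theorem}\label{words} Let $w$ be a word that is not a law in $C_p\wr C_p$, and let $G$ be a finitely generated pro-$p$ group with $P_w(G)>0$. Then $G$ is $p$-adic analytic and soluble.
\end{theorem}

This covers the $n$-Engel word for $p>n$; Engel probabilities in pro-$p$ groups were recently studied in \cite{htv}. It also covers any given word outside the second derived group of the free group, for all sufficiently large $p$. We do not prove the Larsen--Shalev conjecture for arbitrary words.

We follow the scheme used by Acciarri and Shumyatsky \cite{as} for coprime automorphisms with locally nilpotent centralizers, which has its roots in \cite{wize,khushu}. There a Baire category argument gives a law on cosets and hence an identity of the associated Lie algebra. The theorems of Zelmanov and Lazard reduce the problem to groups of finite rank, and a theorem on automorphisms of finite groups completes the proof. In our situation no coset law is available at the outset. We show that a coset on which the law holds with high probability already makes the Lie algebra Engel. An averaging argument then removes the dependence on the number of generators. The use of finitely many translates of a dense set of solutions is borrowed from \cite{sae,am}.

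\section{Preparatory work}

Subgroups of profinite groups are closed, and finite groups count as profinite. The \emph{proportion} of a set in a coset is its relative Haar measure. Unless another word is mentioned, a \emph{solution} is an element $x$ with $x^p=1$, and we write $P(G)=P_{x^p}(G)$. Note that $P_w(G)$ is the infimum of $P_w(G/N)$ over the open normal subgroups $N$.

Put $\nu_x=1+x+\dots+x^{p-1}$. If $V$ is an abelian normal subgroup and $v\in V$, then
\begin{equation}\label{norm}(xv)^p=x^p\cdot(v\nu_x).\end{equation}
If $x$ is a solution and $V$ is a finite $p'$-group, then $V\nu_x=C_V(x)$.

The next three lemmas are well known.

\begin{lemma}\label{dense} Let $X$ be a closed subset of positive measure in a profinite group and let $\delta>0$. For every sufficiently small open normal subgroup $N$ there is $g\in X$ such that $X$ has proportion greater than $1-\delta$ in $gN$.
\end{lemma}
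\begin{proof} We have $\mu(X)=\inf_N\mu(XN)$. Hence $\mu(X)>(1-\delta)\mu(XN)$ for all small $N$, and one of the cosets making up $XN$ is as required.
\end{proof}

\begin{lemma}\label{syl} Let $Y$ be a normal set of $p$-elements in a finite group $G$ and $S$ a Sylow $p$-subgroup. Then $|Y\cap S|/|S|\geq|Y|/|G|$.
\end{lemma}
\begin{proof} The set $Y$ is covered by at most $|G:S|$ conjugates of $Y\cap S$.
\end{proof}

\begin{lemma}\label{unif} Let $u(x,z_1,\dots,z_d)$ be an element of a free pro-$p$ group whose exponent sum in $x$ is not divisible by $p$. Let $G$ be a pro-$p$ group and $y_1,\dots,y_d\in G$. Then $g\mapsto u(g,y_1,\dots,y_d)$ is a measure-preserving bijection of $G$ which permutes the cosets of every open normal subgroup.
\end{lemma}
\begin{proof} It suffices to prove bijectivity for finite $G$. Multiplying $g$ by a central element $z$ multiplies the value of $u$ by $z^\sigma$, where $\sigma$ is the exponent sum. Now apply induction to $G/Z(G)$.
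\end{proof}

Let $G$ be a finitely generated pro-$p$ group and $I$ the augmentation ideal of $\mathbb F_p[[G]]$. The dimension subgroups $D_i=D_i(G)=G\cap(1+I^i)$ form a base of neighbourhoods of $1$. The maps $gD_{i+1}\mapsto g-1+I^{i+1}$ identify
$$\mathcal L(G)=\bigoplus_{i\geq1} D_i/D_{i+1}$$
with a restricted Lie subalgebra of the associative algebra $\bigoplus I^i/I^{i+1}$ (see \cite[Chapters 11, 12]{ddms}). We write $L_p(G)$ for the Lie subalgebra generated by $D_1/D_2$, and $[a,{}_r\,b]$ for $[a,b,\dots,b]$ with $r$ entries $b$.

We need the following results. The first is due to Zelmanov \cite{ze}.

\begin{theorem}\label{zel} Suppose that a Lie algebra satisfies a polynomial identity and has a finite set of generators all commutators in which are ad-nilpotent. Then it is nilpotent.
\end{theorem}

Part (a) below is Lazard's criterion \cite{la}, and part (b) is \cite[Proposition 1]{khushu}.

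\begin{theorem}\label{laz} Let $G$ be a $d$-generator pro-$p$ group such that $L_p(G)$ is nilpotent of class $k$.

{\rm(a)} The group $G$ is $p$-adic analytic. In particular, every open subgroup of $G$ contains a powerful open normal subgroup of $G$.

{\rm(b)} If $G$ is finite, it has a powerful characteristic subgroup of $(p,d,k)$-bounded index.
\end{theorem}

The next theorem is Khukhro's \cite{kh90}. It fixes the meaning of $c$ for the rest of the paper.

\begin{theorem}\label{almost} There is a number $c=c(p)$ with the following property. If a finite nilpotent group has an automorphism of order dividing $p$ with at most $m$ fixed points, then it has a subgroup of $(p,m)$-bounded index and class at most $c$.
\end{theorem}

The following theorem of Larsen and Shalev \cite{ls18} depends on the classification of finite simple groups.

\begin{theorem}\label{comp} Let $w\neq1$ be a word and $G$ a finite group with $P_w(G)\geq\varepsilon>0$. Then the nonabelian composition factors of $G$ have $(w,\varepsilon)$-bounded order.
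\end{theorem}

We close the section with two lemmas.

\begin{lemma}\label{pow} Let $U$ be a finitely generated powerful open normal subgroup of a pro-$p$ group. Suppose that the solutions have proportion at least $\varepsilon>0$ in a coset $gU$. Then there is a solution $x\in gU$ such that every element of $xU^{p^b}$ is conjugate to $x$, where $b$ depends only on $\varepsilon$.
\end{lemma}
\begin{proof} Set $U_i=U^{p^i}$. Then $U_i^{p^j}=U_{i+j}$ and $[U_i,U_j]\leq U_{i+j+1}$ (see \cite[Chapters 1--3]{ddms}). Choose $a\geq1$ with $2^a\geq1/\varepsilon$, and put $s=a+2$ and $n=s+a$. There is a solution $x\in gU$ such that the solutions have proportion at least $\varepsilon$ in $xU_s$.

The group $B=U_s/U_{2s}$ is abelian, and \eqref{norm} gives $|B\nu_x|\leq1/\varepsilon$. Hence $\nu_x$ annihilates $p^aB=U_n/U_{n+2}$. For $i\geq n$ put $B_i=U_i/U_{i+2}$. Since $[U_i,U_i]\leq U_{i+3}$, taking $p$th powers induces an epimorphism $B_i\to B_{i+1}$ commuting with $x$. So $B_i\nu_x=0$ for all $i\geq n$. As $p-\nu_x$ is a multiple of $1-x$ in $\mathbb Z\langle x\rangle$, we obtain
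$$U_{i+1}/U_{i+2}=pB_i\leq B_i(1-x).$$
Thus for each $z\in U_{i+1}$ there is $u\in U_i$ with $[x,u]z\in U_{i+2}$. Then $(xz)^u=x[x,u]z^u\in xU_{i+2}$. Repeating this step, we see that $xU_{n+1}\subseteq x^UU_j$ for every $j$. The class $x^U$ is closed, so we can take $b=n+1$.
\end{proof}

\begin{lemma}\label{abel} Let $K$ be a finite nilpotent group with an automorphism $x$ such that $x^p=1$. If every $x$-invariant abelian subgroup of $K$ has order at most $b$, then $|K|$ is $(p,b)$-bounded.
\end{lemma}
\begin{proof} Since $|Z(K)|\leq b$, we may assume that $K$ is a $q$-group for a prime $q\leq b$. By Thompson's theorem on critical subgroups \cite[Theorem 5.3.11]{gor}, $K$ has a characteristic subgroup $C$ such that $C/Z(C)$ is elementary abelian and $C_K(C)=Z(C)$. It is enough to bound $|C|$.

Commutation is a bilinear map on the $\mathbb F_q$-space $C/Z(C)$ with values in a space of order at most $b$. Let $A$ be a maximal $x$-invariant abelian subgroup of $C$. Then $Z(C)\leq A$ and $|A|\leq b$. For $a$ in a fixed complement of $A/Z(C)$ in $C/Z(C)$, consider the conditions
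$$[a,A]=1,\qquad [a,a^{x^j}]=1\quad(1\leq j<p).$$
They amount to boundedly many homogeneous equations of degree at most $2$. A nonzero solution, together with its images under $\langle x\rangle$, would enlarge $A$. So the Chevalley--Warning theorem bounds the dimension of the complement.
\end{proof}

\section{Proofs}

We begin with the Lie-theoretic step.

\begin{proposition}\label{lie} Let $w=w(x_1,\dots,x_k)$ be a word that is not a law in $C_p\wr C_p$. If $G$ is a finitely generated pro-$p$ group with $P_w(G)>0$, then $L_p(G)$ is nilpotent.
\end{proposition}
\begin{proof} Let $a$ generate a factor of the base group of $C_p\wr C_p$ and let $b$ generate the top group. There are words $s_1,\dots,s_k$ in two letters $y,t$ such that $v(y,t)=w(s_1,\dots,s_k)$ satisfies $v(a,b)\neq1$. Write
$$v=\Big(\prod_j(t^{-k_j}yt^{k_j})^{\alpha_j}\Big)t^\sigma .$$
If $p\nmid\sigma$, substitute $(1,y)$ for $(y,t)$ in the words $s_i$, which turns $v$ into $y^\sigma$. So we may assume that $p\mid\sigma$. Now $v(a,b)\neq1$ means that $\sum\alpha_jT^{k_j}\neq0$ in $\mathbb F_p[T]/(T^p-1)$. By the Vandermonde determinant there is $r$ with $0\leq r\leq p-1$ such that
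$$\kappa=\sum_j\alpha_jk_j^r\neq0\quad\text{in }\mathbb F_p\qquad(\text{here }0^0=1).$$

Take noncommuting variables $U_0,\dots,U_r,V_1,\dots,V_k$ and put $y=1+U_0$ and $t=(1+U_1)\cdots(1+U_r)$. Consider the power series
$$\Psi=w\big((1+V_1)s_1(y,t),\dots,(1+V_k)s_k(y,t)\big)$$
over $\mathbb F_p$. Let $f(U_0,\dots,U_r)$ be the part of $\Psi$ that involves no $V_i$ and has degree exactly one in each $U_j$. We claim that
\begin{equation}\label{f} f(U_0,U,\dots,U)=\kappa\,[U_0,{}_r\,U].\end{equation}
Indeed, let $\tau_0,\dots,\tau_r$ be central elements with $\tau_j^2=0$. The left side of \eqref{f} is the coefficient of $\tau_0\cdots\tau_r$ in $v(y,t)$ for $y=1+\tau_0U_0$ and $t=\prod_{j\geq1}(1+\tau_jU)$. For this $t$ we have $t^n=\prod_{j\geq1}(1+n\tau_jU)$, and in particular $t^\sigma=1$. Therefore
$$v(y,t)=1+\tau_0\sum_j\alpha_jt^{-k_j}U_0t^{k_j}.$$
Conjugation by $1+n\tau_jU$ sends $Z$ to $Z+n\tau_j[Z,U]$. So the coefficient of $\tau_1\cdots\tau_r$ in $t^{-n}U_0t^n$ is $n^r[U_0,{}_r\,U]$, and \eqref{f} follows.

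By Lemma \ref{dense} there are a number $m$ and a coset $C$ of the direct power $D_m\times\dots\times D_m$ in $G^k$ in which the solutions of $w=1$ have proportion greater than $1-2^{-p}$. Let $d_0,\dots,d_r\geq m$ and take arbitrary elements $y_j\in D_{d_j}$. For $J\subseteq\{0,\dots,r\}$, let $s_i^J\in D_m$ be the value of $s_i(y_0,\,y_1\cdots y_r)$ after the $y_j$ with $j\notin J$ have been replaced by $1$. There are at most $2^p$ subsets $J$, and translations preserve measure. Hence a single tuple $(g_1,\dots,g_k)\in C$ satisfies
$$w(g_1s_1^J,\dots,g_ks_k^J)=1\qquad\text{for all }J.$$
The left side is the value of $\Psi$ in $\mathbb F_p[[G]]$ at $V_i=g_i-1$, $U_j=y_j-1$ for $j\in J$, and $U_j=0$ for $j\notin J$.

Add these equalities with signs $(-1)^{|J|}$. The right sides cancel. On the left, only the monomials of $\Psi$ containing every $U_j$ survive. Put $d=d_0+\dots+d_r$. The surviving monomials that do not belong to $f$ have an additional factor, so their values lie in $I^{d+1}$. Hence
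$$f(y_0-1,\dots,y_r-1)\in I^{d+1}.$$
Thus $f$ vanishes on homogeneous elements of the ideal $M=\bigoplus_{i\geq m}D_i/D_{i+1}$ of $\mathcal L(G)$. Being multilinear, it vanishes on $M$. By \eqref{f},
$$[u,{}_r\,z]=0\qquad\text{for all }u,z\in M.$$

Choose $s$ with $p^s\geq m$. For any $z\in\mathcal L(G)$ the element $z^{p^s}$ lies in $M$, and $\operatorname{ad}(z^{p^s})=(\operatorname{ad}z)^{p^s}$. This operator maps $\mathcal L(G)$ into $M$, so its $(r+1)$th power is zero. Therefore $\mathcal L(G)$ satisfies the Engel identity of degree $p^{s+1}$. Theorem \ref{zel} now shows that $L_p(G)$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{words}] By Proposition \ref{lie} and Theorem \ref{laz}(a), the group $G$ is $p$-adic analytic. A compact $p$-adic analytic group with a probabilistic identity is virtually soluble \cite{kotvw}. Being a pro-$p$ group, $G$ is soluble.
\end{proof}

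From now on we deal with the word $x^p$. It is not a law in $C_p\wr C_p$, so Proposition \ref{lie} applies to it.

\begin{proposition}\label{dgen} A $d$-generator finite $p$-group $G$ with $P(G)\geq\varepsilon$ has a subgroup of $(p,d,\varepsilon)$-bounded index and class at most $c$.
\end{proposition}
\begin{proof} We first show that the class of $L_p(G)$ is $(p,d,\varepsilon)$-bounded. Otherwise there are groups $G_n=F/R_n$ satisfying the hypothesis for which this class tends to infinity, where $F$ is the free pro-$p$ group of rank $d$. After passing to a subsequence we may assume that, for each $j$, the subgroup $R_nD_j(F)$ is independent of $n$ for large $n$. Denote it by $S_j$ and let $\Gamma=\varprojlim F/S_j$.

For each $j$ we have $\Gamma/D_j(\Gamma)\cong G_n/D_j(G_n)$ for large $n$. Hence $P(\Gamma)\geq\varepsilon$, and $L_p(\Gamma)$ is nilpotent by Proposition \ref{lie}, say of class $k$. The component of degree $k+1$ of $L_p(G_n)$ depends only on $G_n/D_{k+2}(G_n)$, so it is zero for large $n$. This is a contradiction.

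By Theorem \ref{laz}(b), $G$ has a powerful normal subgroup $U$ of bounded index. It has boundedly many generators. The solutions have proportion at least $\varepsilon$ in some coset of $U$. Lemma \ref{pow} gives a solution $x$ with $|x^G|\geq|U^{p^b}|$. So $|C_G(x)|\leq|G:U^{p^b}|$, which is bounded. It remains to apply Theorem \ref{almost} to conjugation by $x$.
\end{proof}

\begin{proposition}\label{pgp} There is a number $e=e(p,\varepsilon)$ such that every finite $p$-group $G$ with $P(G)\geq\varepsilon$ satisfies the law $[x_1^e,\dots,x_{c+1}^e]\equiv1$.
\end{proposition}
\begin{proof} Fix arbitrary $y_1,\dots,y_{c+1}\in G$, and for $g\in G$ put $K_g=\langle g,y_1,\dots,y_{c+1}\rangle$. Choose independently a random element $g\in G$ and a random element $u$ of the free pro-$p$ group on $x,z_1,\dots,z_{c+1}$. We estimate the probability that $u(g,y_1,\dots,y_{c+1})$ is a solution.

For fixed $g$ this element is uniformly distributed in $K_g$. So the probability equals the average of $P(K_g)$. On the other hand, with probability $1-1/p$ the exponent sum of $u$ in $x$ is not divisible by $p$. For each such $u$ the element is uniformly distributed in $G$, by Lemma \ref{unif}. Hence $P(K_g)\geq(1-1/p)\varepsilon\geq\varepsilon/2$ for some $g$.

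By Proposition \ref{dgen}, this $K_g$ has a subgroup of class at most $c$ and index at most $n$, where $n$ depends only on $p$ and $\varepsilon$. That subgroup contains every $y_i^{n!}$, and we take $e=n!$.
\end{proof}

We now pass to arbitrary finite groups. As usual, $F(G)$ is the Fitting subgroup.

\begin{proposition}\label{fit} Let $G$ be a finite group with $P(G)\geq\varepsilon$. Then $|G:F(G)|$ is $(p,\varepsilon)$-bounded, and some solution has at most $2/\varepsilon$ fixed points in $O_{p'}(F(G))$.
\end{proposition}
\begin{proof} In this proof ``bounded'' means $(p,\varepsilon)$-bounded. Put $m=2/\varepsilon$ and fix a chief series $1=G_0<\dots<G_n=G$. For a solution $x$, let $n_i(x)$ be the number of solutions in the coset $xG_i/G_{i-1}$ of $G/G_{i-1}$. Set
$$\lambda_i(x)=|G_i/G_{i-1}|/n_i(x)\geq1,\qquad\lambda(x)=\prod_i\lambda_i(x).$$
Start with the identity of $G/G_n$ and lift it at random, one step at a time, choosing uniformly among the solutions that lie above the previous one. Stop if there are none. The probability of arriving at the solution $x\in G$ is $\prod_i n_i(x)^{-1}=\lambda(x)/|G|$. Hence $\sum_x\lambda(x)\leq|G|$. It follows that
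\begin{equation}\label{good}\text{at least }\varepsilon|G|/2\text{ solutions }x\text{ satisfy }\lambda(x)\leq m.\end{equation}

Let $x$ be such a solution. Suppose that $G_i/G_{i-1}$ is a product of $k$ copies of a nonabelian simple group $S$. Then $x$ has at least $k/p$ orbits on these copies. The equation $(xz)^p=1$ for $z\in G_i/G_{i-1}$ splits into independent equations, one for each orbit. By Theorem \ref{kk} none of them holds identically. Therefore
$$\lambda_i(x)\geq(1-|S|^{-p})^{-k/p}.$$
As $|S|$ is bounded by Theorem \ref{comp}, the product of the orders of all nonabelian chief factors is bounded.

Let $V$ be the direct sum of the abelian factors $G_i/G_{i-1}$, and put $\Gamma=G/C_G(V)$. The subgroup $F(G)$ is the intersection of the centralizers of all the factors $G_i/G_{i-1}$. So $|C_G(V):F(G)|$ is bounded, and we need to bound $|\Gamma|$. The generalized Fitting subgroup of $\Gamma$ contains its centralizer, and its quotient by $F(\Gamma)$ is a product of nonabelian simple groups. It is therefore enough to bound the order of $F(\Gamma)=Q\times K$, where $Q$ is a $p$-group and $K$ is a $p'$-group.

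For an abelian factor, \eqref{norm} gives $\lambda_i(x)=|(G_i/G_{i-1})\nu_x|$. By \eqref{good}, the normal set
$$Y=\{x\in\Gamma:\ x^p=1,\ |V\nu_x|\leq m\}$$
has at least $\varepsilon|\Gamma|/2$ elements. In a coprime action, the number of fixed points is the product of the numbers of fixed points in the factors of an invariant normal series. Together with the Jordan--H\"older theorem this gives $|C_K(x)|\leq m$ for $x\in Y$. In the same way, any solution as in \eqref{good} has at most $m$ fixed points in $O_{p'}(F(G))$, which is the second assertion of the proposition.

Next we show that
\begin{equation}\label{ax}\begin{gathered}\text{if }x\in Y\text{ normalizes an abelian subgroup }A\leq F(\Gamma),\\ \text{then }|[A,x]|\text{ is bounded.}\end{gathered}\end{equation}
For a prime $q$, let $V_q$ be the $q$-part of $V$. It is centralized by $O_q(\Gamma)$, so $A$ acts on it as a $q'$-group. After extending the ground field we can decompose $V_q$ into eigenspaces for $A$. The eigenspaces whose characters are nontrivial on $[A,x]$ are exactly those moved by $x$, and they fall into orbits of length $p$. Their sum is the extension of $W_q=[V_q,[A,x]]$. Hence $|W_q|=|W_q\nu_x|^p$, and so $|\bigoplus_qW_q|\leq m^p$. Since $[A,x]$ acts faithfully on $\bigoplus_q W_q$, statement \eqref{ax} follows.

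Fix $x\in Y$. Every $x$-invariant abelian subgroup $A$ of $K$ equals $[A,x]\times C_A(x)$, so it has bounded order. By Lemma \ref{abel}, $|K|$ is bounded.

It remains to deal with $Q$. Let $S$ be a Sylow $p$-subgroup of $\Gamma$, and let $A$ be maximal among the abelian normal subgroups of $S$ contained in $Q$. Then $C_Q(A)=A$, so it suffices to bound $|A|$. By Lemma \ref{syl}, the set $Y$ has proportion at least $\varepsilon/2$ in some coset $x_0A$, where $x_0\in Y\cap S$. By \eqref{ax}, the subgroup $A_0=C_A(x_0)$ has bounded index in $A$. Choose $x\in Y\cap x_0A$ such that $Y$ has proportion at least $\varepsilon/2$ in $xA_0$. The element $x$ centralizes $A_0$, so the set $B=\{a\in A_0:xa\in Y\}$ lies in $E=\{a\in A_0:a^p=1\}$. Therefore $|A_0:E|\leq2/\varepsilon$ and $|B|\geq\varepsilon|E|/2$.

Let $|E|=p^t$. The group $E$ acts faithfully on the $p'$-part of $V$. Decompose this part into a direct sum of irreducible modules for the elementary abelian group $E\langle x\rangle$. The kernel of each summand is the kernel of a linear form on $E\langle x\rangle$. We can select $t$ summands whose forms $\chi_1,\dots,\chi_t$ are linearly independent on $E$. If $\chi_i(xa)=0$, the corresponding summand lies in $V\nu_{xa}$. So for $a\in B$ at most $\log_2m$ of the values $\chi_i(xa)$ are zero. But for a random $a\in E$ these values are independent and uniformly distributed in $\mathbb F_p$. The probability that at most $\log_2m$ of them vanish tends to $0$ as $t\to\infty$. Since it is at least $\varepsilon/2$, the number $t$ is bounded. Thus $|A|$ is bounded, as required.
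\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] By the usual inverse limit argument we may assume that $G$ is finite. Proposition \ref{fit} bounds $|G:F(G)|$. Write $F(G)=O_p(G)\times K$. By Lemma \ref{syl}, a Sylow $p$-subgroup $S$ of $G$ has $P(S)\geq\varepsilon$. Hence $O_p(G)$ satisfies the law of Proposition \ref{pgp}. By Proposition \ref{fit} and Theorem \ref{almost}, $K$ has a subgroup of bounded index and class at most $c$.

Consequently $G$ satisfies the law $[x_1^e,\dots,x_{c+1}^e]\equiv1$ for some $e$ depending only on $p$ and $\varepsilon$. All simple commutators of weight $c+1$ in the generators of $G^e$ are trivial, so $G^e$ has class at most $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}] A residually finite group embeds in its profinite completion, so we may assume that $G$ is profinite. The law is given by Theorem \ref{main}. If $G$ is finitely generated, then $G/G^e$ is finite by the solution of the restricted Burnside problem.
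\end{proof}

\begin{proof}[Proof of Theorem \ref{coset}] By Theorem \ref{main} and Lemma \ref{dense} there are an open pronilpotent normal subgroup $N$ and a solution $g$ such that the solutions have proportion greater than $1-p^{-2}$ in $gN$. Write $N=S\times K$, where $S$ is the Sylow $p$-subgroup of $N$. For $u\in S$ and $z\in K$ we have
$$(guz)^p=(gu)^p(gz)^p,\qquad (gu)^p\in S,\quad(gz)^p\in K.$$
So the solutions have proportion greater than $1-p^{-2}$ both in $gS$ and in $gK$.

In a finite $g$-invariant quotient $\bar K$ of $K$, Sylow's theorem shows that the corresponding proportion is $1/|C_{\bar K}(g)|$. It must therefore equal $1$. Thus $(gz)^p=1$ for all $z\in K$, and it is enough to find the required coset inside $gS$. The element $(gu)^p$ depends only on $u$ and the automorphism of $S$ induced by $g$. So we may work in the semidirect product $\Gamma=S\rtimes\langle g\rangle$, where $g$ now has order exactly $p$.

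Suppose first that $G$ is finitely generated. Then so is $\Gamma$. By Proposition \ref{lie} and Theorem \ref{laz}(a), $S$ contains a powerful open normal subgroup $U$ of $\Gamma$. The solutions have positive proportion in some coset of $U$ contained in $gS$. By Lemma \ref{pow} they contain a coset of $U^{p^b}$ lying in $gS$. This proves the theorem with $a=1$ in this case.

In the general case we show that every $y\in gS$ has finite order. The Baire category theorem, applied to the closed sets $\{y\in gS:y^{p^a}=1\}$, then completes the proof.

Fix $y\in gS$. Choose $g_1,g_2\in gS$ at random. In the free pro-$p$ group on $x_1,x_2,x_3$, choose at random an element $u$ whose total exponent sum is congruent to $1$ modulo $p$. With probability $1-p^{-2}$ its exponent sum in $x_1$ or in $x_2$ is not divisible by $p$. For such $u$, Lemma \ref{unif} shows that $u(g_1,g_2,y)$ is uniformly distributed in $gS$. For fixed $g_1,g_2$, the same element is uniformly distributed in $yT_0$, where $T=\langle g_1,g_2,y\rangle$ and $T_0=T\cap S$. So we can choose $g_1,g_2$ for which the proportion of solutions in $yT_0$ is greater than $(1-p^{-2})^2$, and hence greater than $1-1/p$. By Corollary \ref{cor}, $T$ has an open nilpotent normal subgroup $M$.

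Assume that $y$ has infinite order. Then some power of $y$ defines an element of infinite order in a factor $V=\gamma_i(M)/\gamma_{i+1}(M)$. The finite $p$-group $T/M$ acts on $V\otimes_{\mathbb Z_p}\overline{\mathbb Q}_p$, and $y$ has a nonzero fixed vector in some irreducible summand $W$. In particular, $\nu_y\neq0$ on $W$.

If $z\in T$ and $\nu_z\neq0$ on $W$, then the kernel of $\nu_z$ has infinite index in $V$. By \eqref{norm}, the solutions then have proportion zero in the coset $zV$ of $T/\gamma_{i+1}(M)$. So almost all solutions $z\in T$ satisfy $\nu_z=0$ on $W$. Therefore
\begin{equation}\label{last}\{z\in yT_0:\nu_z=0\text{ on }W\}\text{ has proportion greater than }1-1/p.\end{equation}
As $\nu_y\neq0$ on $W$, the normal subgroup $T_0$ acts nontrivially on $W$. Hence some $z_0\in T_0$ acts as multiplication by a primitive $p$th root of unity. For any $z$, the operator $\sum_{j=0}^{p-1}\nu_{zz_0^j}$ is then multiplication by $p$ on $W$. So at least one of the $p$ operators $\nu_{zz_0^j}$ is nonzero. This contradicts \eqref{last}, and the theorem is proved.
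\end{proof}

\end{document}
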